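\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint,enumitem,hyperref}
\DeclareMathOperator{\divo}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sJ}{\mathsf{J}}
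\newcommand{\sK}{\mathsf{K}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\dth}{\partial_\theta}

\begin{document}
\begin{center}
{\Large From Vortex Lattices in an Ideal Fluid to Nonlinear Elastodynamics}\\[0.5cm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that solutions of the two-dimensional incompressible Euler equations that start from a well-prepared lattice of vortex patches converge weakly to solutions of incompressible nonlinear elastodynamics as the lattice spacing tends to zero. The patches fill a small but fixed fraction of the fluid, and the velocity oscillates with an amplitude of order one. The stored energy is the kinetic energy of a steady vortex lattice. For this class of flows, the result confirms Kelvin's proposal that an ideal fluid can carry elastic shear waves, and it justifies the convection of microstructure of McLaughlin, Papanicolaou and Pironneau. Large deformations are handled with an atomistic Gårding inequality.
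\end{abstract}

\section{Introduction}

An ideal incompressible fluid offers no resistance to shear. Every parallel shear flow is a steady solution of the Euler equations. An incompressible elastic solid behaves differently: its stress depends on the deformation it has undergone, and a shear disturbance travels through it as a wave.

Now suppose that the fluid is filled with vortices of size $\eps$, so that its velocity has oscillations of order one on this scale. The mean flow then feels a Reynolds stress. The homogenization problem for the Euler equations asks for a closed law that determines this stress as $\eps\to0$.

In 1887 Kelvin \cite{Kelvin} proposed that such a fluid transmits transverse waves as a solid does. He could not exclude that the vortices rearrange themselves, and he ended with ``the Scottish verdict of not proven''. A century later, McLaughlin, Papanicolaou and Pironneau \cite{MPP} studied the problem by a formal two-scale expansion, see also \cite{HYW}. In their picture the microstructure is convected and deformed by the mean flow, and the Reynolds stress depends on the deformation gradient. Independently, Tkachenko \cite{Tk} computed the linear waves of a lattice of point vortices and found that the triangular lattice has a positive shear modulus.

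A proof has to follow the vortices through $\eps^{-1}$ turnover times, while the usual stability estimates lose a factor $e^{C/\eps}$. The rigorous examples known to us avoid this problem by a special structure. DiPerna and Majda \cite{DM} use three-dimensional flows with a passively transported component. Cheverry and Guès \cite{CG} construct oscillations with a single phase for the pressureless equations, locally in space. Both works show that a weak limit need not solve the Euler equations. To our knowledge, no effective equation with an elastic Reynolds stress has been derived rigorously from the Euler equations.

We give such a derivation in two dimensions. The microstructure is a lattice of vortex patches with spacing $\eps$ and radius about $r\eps$, in a uniform background of opposite vorticity. The number $r$ is small but independent of $\eps$. For each deformation gradient $F$ there is a steady lattice flow $w_F$, and we take its kinetic energy per cell as the stored energy. Consider a smooth solution of incompressible elastodynamics for this energy, with velocity $v$. Our main result, Theorem~\ref{thm:main}, provides exact solutions of the Euler equations with
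\[
u^\eps=v+w_F\big(FA^\eps/\eps\big)+O(\eps|\log\eps|)
\]
uniformly in space and time, where $A^\eps$ is the Lagrangian label up to a correction of order $\eps$. This holds for as long as the elastic solution is smooth and its deformation gradients are stable in the sense of Section~\ref{sec:stab}. We prove that a neighborhood of the triangular lattice is stable. Kelvin's waves are obtained in Corollary~\ref{cor:kelvin}.

The proof treats the vortices as the atoms of a crystal. For atoms with short-range forces, the dynamic Cauchy-Born rule was justified for small displacements in \cite{EM,OT}. Braun \cite{Braun} reached large deformations. He showed that stability of every frozen, homogeneous lattice implies a discrete Gårding inequality, and that the lower order term in this inequality does no harm in the dynamic problem. This idea is the basis of our stability estimate.

Two further obstacles are specific to the fluid. First, the interaction has long range. We use an Ewald splitting whose short-range part is a stable crystal potential by itself. The long-range part is treated by a modulated energy in the manner of \cite{Brenier,Serfaty}. For particle systems that method leads to the Euler equations, in regimes where the energy of the microscopic arrangement is negligible \cite{HKI,Ros,RS}. Here that energy has order one and produces the stress. Second, each patch has infinitely many shape modes. Their energy is negative, while lattice waves have positive energy, so the second variation is indefinite. We use the gap between the two ranges of frequencies to construct a second almost conserved quantity, by a Riccati transformation of the kind familiar from singular perturbation theory \cite{Chang}. Nonlinear terms are then controlled by Strang's device \cite{Strang} of using a very accurate approximate solution.

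The scope of the result is as follows. The initial contours must lie within a high power of $\eps$ of a prepared configuration, and we have not optimized this power. We make no claim about arbitrary cellular flows, many of which are unstable, or about three-dimensional vortex tangles.

Section~\ref{sec:models} introduces the two models. Section~\ref{sec:prep} discusses stability and lattice sums. In Section~\ref{sec:cont} we build approximate solutions from a solution of the continuum equations. Section~\ref{sec:vortex} contains the Gårding inequality, the stability estimate, and the main theorem. Two computations are left to the appendices.

\section{The Models}\label{sec:models}

We identify $\R^2$ with $\mathbb C$ and write $x\wedge y=(ix)\cdot y$. Let $\Lambda$ be the triangular lattice with cell area $1$ and a real shortest vector. Set $\T=\R^2/\Lambda$ and $\Lambda^*=\{k: k\cdot\Lambda\subset2\pi\mathbb Z\}$.

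\subsection{The Continuum Model}

A deformation is a diffeomorphism $Y(\tau,\cdot)$ of $\R^2$ such that $Y(\tau,\alpha)-\alpha$ is $\Lambda$-periodic. Given an energy density $W$, the equations of incompressible elastodynamics on $[0,T_0]\times\T$ are
\begin{equation}\label{eq:elast}
\partial_\tau Y=v\circ Y,\qquad
\partial_\tau v+v\cdot\nabla v+\nabla p=\big(\divo DW(\nabla Y)\big)\circ Y^{-1},\qquad \det\nabla Y=1 .
\end{equation}
By a Galilean transformation we may, and will, assume that all velocity fields have mean zero.

\subsection{The Fluid Model}

Let $\eps=1/n$ with $n\in\mathbb N$. A field $u^\eps(\tau,X)=u(\tau/\eps,X/\eps)$ solves the incompressible Euler equations on $[0,T_0]\times\T$ if and only if $u(t,x)$ solves them on $[0,T_0/\eps]\times\R^2/n\Lambda$. We work with $u$.

Consider disjoint patches $P_a$, $a\in\Lambda$, with counterclockwise boundaries $z_a\colon S^1\to\R^2$, where $z_a-a$ is $n\Lambda$-periodic in $a$. Sums and $\ell^2$-norms in $a$ extend over one period and carry no weights. Sums in $\beta$ extend over all of $\Lambda$. For a fixed $r>0$ set
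\[
\gamma=\frac1{\pi r^2},\qquad \rho=\gamma\sum_a\mathbf 1_{P_a},\qquad \Psi=(-\Delta)^{-1}\rho,\qquad u=-i\nabla\Psi ,
\]
where $(-\Delta)^{-1}$ discards the zero Fourier mode. Thus $\curl u=\rho-\fint\rho$. If $g^n$ is the Green function of the torus, the velocity on the contours is
\[
\cU[z]_a(\theta)=u(z_a(\theta))=\gamma\sum_{a'}\int g^n\big(z_a(\theta)-z_{a'}(\theta')\big)\,\dth z_{a'}(\theta')\,d\theta' .
\]
It satisfies
\begin{equation}\label{eq:flux}
\cU[z]\wedge\dth z=\dth\big(\Psi\circ z\big).
\end{equation}
Let $V_a(t,\theta)$ be any real functions. If
\begin{equation}\label{eq:contour}
\partial_tz+V\dth z=\cU[z],
\end{equation}
then the contours move with the normal velocity of the fluid. Hence $u$ is a weak solution of the Euler equations with bounded vorticity. By Yudovich's theorem \cite[Ch.~8]{MB} it is the only such solution with its initial value.

\subsection{The Cauchy-Born Rule}

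Let $\Pi$ be the projection onto the Fourier modes $|m|\ge2$ on $S^1$. For a small real $h\in\Pi H^{10}(S^1)$, the curve $\sqrt{1+2h}\,e^{i\theta}$ encloses the area $\pi$. Let $\zeta[h]$ be the translate of this curve whose interior $\Omega_h$ has centroid $0$. For a matrix $F$, consider the patches $F\beta+r\Omega_h$, $\beta\in\Lambda$. We denote by $\Psi[F,h](\theta)$ the value of their $F\Lambda$-periodic stream function at $r\zeta[h](\theta)$. The flow is steady if $\Psi[F,h]$ is constant.

The following desingularization argument is of a well-known type, cf.\ \cite{HM}.

\begin{prop}\label{prop:steady}
Let $\cK\subset SL(2)$ be compact. For $F$ near $\cK$ and small $r$ there is a unique small $h_F\in\Pi H^{10}$ such that $\Psi[F,h_F]$ is constant. It is smooth in $F$, and $h_F$ and $D_Fh_F$ are $O(r^2)$. The derivative of $h\mapsto\Pi\dth\Psi[F,h]\in\Pi H^9$ at $h_F$ is invertible.
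\end{prop}
\begin{proof}
Near $0$, the Green function of $\R^2/F\Lambda$ is $-\frac1{2\pi}\log|x|+g_F(x)$ with $g_F$ smooth and even. With $\cU_0$ from Lemma~\ref{lem:contour},
\[
\dth\Psi[F,h]=\cU_0[\zeta]\wedge\dth\zeta+\dth\fint_{\Omega_h}g_F\big(r(\zeta-y)\big)\,dy .
\]
This is smooth in $(F,h,r)$, and the second term is $O(r^2)$. The first term vanishes at $h=0$. In its linearization, moving the point of evaluation changes the stream function by $-h/(2\pi)$, and changing the domain acts as the multiplier $1/(2\pi|m|)$. So the derivative at $r=0$ is the multiplier $-\frac{im}{2\pi}(1-\frac1{|m|})$, an isomorphism $\Pi H^{10}\to\Pi H^9$. The implicit function theorem solves $\Pi\dth\Psi[F,h]=0$. By uniqueness and point symmetry, $h_F$ and $\Psi[F,h_F]$ are $\pi$-periodic. Hence the modes $m=\pm1$ vanish too.
\end{proof}

Let $w_F$ be the velocity of this steady flow. The Cauchy-Born energy density and the Reynolds stress are
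\[
W_{\rm CB}(F)=\frac12\int_{\R^2/F\Lambda}|w_F|^2\,dx,\qquad \mathcal R(F)=\fint_{\R^2/F\Lambda}w_F\otimes w_F\,dx .
\]
From now on $W=W_{\rm CB}$ in \eqref{eq:elast}.

\section{Preparations}\label{sec:prep}

\subsection{Stability}\label{sec:stab}

For $\kappa>0$ let $\chi(k)=\exp(-|k|^2/(\kappa^2-|k|^2))$ if $|k|<\kappa$, and $\chi(k)=0$ otherwise. Then $\chi\le(1-|k|^2/\kappa^2)_+$, and $\chi$ is increasing in $\kappa$. We always take $4\kappa|F|$ smaller than the shortest nonzero vector of $\Lambda^*$, for all $F$ under consideration. Define a kernel $g_s$ on $\R^2$ and an operator $\cG$ on the torus by
\[
\hat g_s(k)=\frac{1-\chi(k)}{|k|^2},\qquad \cG=\chi(D)(-\Delta)^{-1}.
\]
Since $\hat g_s$ is smooth, $g_s$ and its derivatives decay rapidly. The function $g_s+\frac1{2\pi}\log|x|$ is smooth. The velocity splits as
\[
u=u_s+u_l,\qquad u_s=-i\nabla g_s*\rho,\qquad u_l=-i\nabla\cG\rho .
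\]
For the steady lattices $u_l=0$.

For $F\in SL(2)$ and $\Gamma=F^{-T}\Lambda^*$, the dynamical matrix of the lattice of point vortices is
\begin{align*}
\sD_F(k)&=\sD^s_F(k)+\sum_{k'\in k+\Gamma}\chi(k')\frac{k'\otimes k'}{|k'|^2},\\
\sD^s_F(k)&=\sum_{\beta\ne0}\big(1-\cos(k\cdot F\beta)\big)\nabla^2g_s(F\beta).
\end{align*}
Poisson summation, applied to the difference of two kernels $g_s$, shows that $\sD_F$ does not depend on $\kappa$. We call $F$ \emph{stable} if $\sD_F(k)\ge\lambda\dist(k,\Gamma)^2$ for some $\lambda>0$ and all $k\notin\Gamma$. Let $\mathcal V$ be the set of stable $F$. It does not depend on $r$.

\begin{prop}\label{prop:tri}
We have $SO(2)\subset\mathcal V$, and $e_1\cdot\sD_{\rm Id}(te_2)e_1=\frac{t^2}{16\pi}+O(t^4)$.
\end{prop}

The dispersion relation is due to Tkachenko \cite{Tk}, and a related inequality for Gaussian interactions is proved in \cite{Leble}. We give a short complete proof in Appendix~\ref{app:tri}.

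For $\xi\colon\Lambda/n\Lambda\to\R^2$ write $D_\beta\xi_a=\xi_{a+\beta}-\xi_a$, and let $D\xi$ collect the nearest neighbor differences. Then $\|D_\beta\xi\|\le C|\beta|\|D\xi\|$.

\begin{lem}\label{lem:frozen}
The set $\mathcal V$ is open in $SL(2)$. If $\cK\subset\mathcal V$ is compact, there are $\kappa,\lambda_1>0$ such that for all $F\in\cK$, $n$ and $\xi$
\begin{equation}\label{eq:frozen}
\frac12\sum_a\sum_{\beta\neq0}\nabla^2g_s(F\beta)[D_\beta\xi_a,D_\beta\xi_a]\ge\lambda_1\|D\xi\|^2 .
\end{equation}
\end{lem}
\begin{proof}
By Plancherel's identity, \eqref{eq:frozen} amounts to $\sD_F^s(k)\ge c\dist(k,\Gamma)^2$. Let $F\in\mathcal V$. Near $0$ we have $\sD_F(k)=k\otimes k/|k|^2+R(k)$, where $|R(k)|\le C|k|^2$ and $R(k)\ge\lambda|k|^2$ in the direction $ik$. Thus, for $\kappa$ small and $|k|\le\kappa$,
\[
\sD^s_F(k)\ge\kappa^{-2}k\otimes k+R(k)\ge\tfrac\lambda2|k|^2 .
\]
For $\dist(k,\Gamma)\ge\kappa$ we have $\sD^s_F=\sD_F$. This proves \eqref{eq:frozen} for one $F$. The inequality persists for nearby $F'$, since its left side changes by at most $C|F-F'|\|D\xi\|^2$. It also persists when $\kappa$ decreases, since $\sD^s$ then increases. Both claims follow from $\sD\ge\sD^s$ and compactness.
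\end{proof}

We now fix $\cK$ and $\kappa$. Define
\[
\mathcal W(F,h)=\frac12\sum_\beta\fint_{\Omega_h}\fint_{\Omega_h}g_s\big(F\beta+r(y'-y)\big)\,dy\,dy',\qquad W_s(F)=\mathcal W(F,h_F).
\]
Parseval's identity gives $W_s=W_{\rm CB}+\hat g_s(0)/(2\det F)$. By the Piola identity, \eqref{eq:elast} is unchanged if we replace $W_{\rm CB}$ by $W_s$. The stream function is constant on the boundary of the steady patch and the area is fixed, so $\partial_h\mathcal W(F,h_F)=0$. Therefore
\begin{equation}\label{eq:DW}
DW_s(F)=\partial_F\mathcal W(F,h_F),\qquad D^2W_s(F)[e\otimes q,e\otimes q]\ge c|e|^2|q|^2
\end{equation}
for $F\in\cK$ and small $r$. Indeed, up to $O(r)$ the second derivative is $\frac12\sum_{\beta\ne0}(q\cdot\beta)^2\nabla^2g_s(F\beta)[e,e]$, and this is positive by the long wave limit of \eqref{eq:frozen}.

\subsection{Lattice Sums}

Let $(Y,v)$ be a smooth solution of \eqref{eq:elast} with $\nabla Y\in\cK$. \emph{Constants $C_0$ depend only on $\cK$. Constants $C$ may also depend on $r$, $T_0$ and $Y$.} First $r$ is chosen small in terms of $\cK$, and $\eps$ is chosen last.

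We call a family $c_a(t)$ \emph{slow} if $c_a(t)=c(\eps t,\eps a,\eps)$ with $c$ smooth on $[0,T_0]\times\T\times[0,\eps_0]$. For functions of $\theta$ we require smoothness with values in $H^9(S^1)$. Let $\cX$ be the space of lattice functions with the norm
\[
\|\xi\|_\cX^2=\|D\xi\|^2+L^2\eps^2\|\xi\|^2 .
\]
The constant $L\ge1$ is chosen after $r$ and $Y$, so large that the terms $C\eps\|\xi\|$ in Lemma~\ref{lem:sums}(ii) and in the product rule for the slow weights used below are at most $\|\xi\|_\cX$. Multiplication by such a weight $c$ then has norm at most $\sup|c|+1$ on $\cX$. For small $\eps$ we have $\eps\|\xi\|\le\|\xi\|_\cX\le C_0\|\xi\|$.

Consider points $p_a=\eps^{-1}Y(\eps t,\eps a)+q_a$ with $q$ slow. For small $\eps$, the distance $|p_a-p_{a'}|$ is comparable to $|a-a'|$ with a constant $C_0$. Set $S\phi=(\phi(p_a))_a$, so that $S^*\xi=\sum_a\xi_a\delta_{p_a}$. Let $f_\low$ be the part of $f$ with frequencies $|k|\le2\kappa$. Unlabeled norms are $L^2$- or $\ell^2$-norms.

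\begin{lem}\label{lem:sums}
\begin{enumerate}[label=(\roman*)]
\item If $c$ is slow, the Fourier coefficients with $|k|\le3\kappa$ of $\sum_ac_a\delta_{p_a}$ and $\int c_a\delta_{p_a}\,da$ differ by $O(\eps^\infty)$.
\item If $\phi=\phi_\low$, then $\|S\phi\|\le C_0\|\phi\|$ and $\|DS\phi\|\le C_0\|\nabla\phi\|$. Moreover,
\[\|\nabla(S^*\xi)_\low\|\le C_0\|D\xi\|+C\eps\|\xi\|.\]
\item Let $\tilde v(x)=v'(\eps x)$, with $v'$ divergence free and bounded in $C^\infty(\T)$, and let $|\mu|\le4$. The Fourier matrix of $[\tilde v\cdot\nabla,\partial^\mu\cG]$ vanishes if $k=0$ or $k'=0$. Its other entries are bounded by
\[C_j\,\eps\,|k'|^{|\mu|-2}\big(1+|k-k'|/\eps\big)^{-j}\quad\text{for every }j.\]
The entries with $\max\{|k|,|k'|\}>2\kappa$ form an operator with a kernel of size $O(\eps^\infty)$.
\item Let $S'$ belong to a second such family of points. The operator $S\partial^\mu\cG S'^*$ has norm at most $C_0$ on $\ell^2$ if $2\le|\mu|\le4$, on $\cX$ if $|\mu|=2$, and from $\cX$ to $\ell^2$ if $|\mu|=3$. Its time derivative is bounded by $C\eps$ in the same norms.
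\end{enumerate}
\end{lem}
\begin{proof}
(i) By Poisson summation the difference is a sum over $G\in\Lambda^*\setminus\{0\}$ of integrals over $\T$ with smooth amplitudes and phases $(G\cdot\alpha-k\cdot Y(\alpha))/\eps$. Since $|G-\nabla Y^Tk|\ge|G|/4$, we can integrate by parts arbitrarily often.

(ii) Take a Schwartz function $\varphi$ with $\hat\varphi=1$ on $B_{2\kappa}$ and $\hat\varphi=0$ outside $B_{3\kappa}$. From $\phi=\varphi*\phi$ we get $\sum_a\sup_{B(p_a,R)}|\phi|^2\le C_0(R)\|\phi\|^2$. This gives the first two bounds. If $p_{a(x)}$ is a point nearest to $x$, then
\[
\nabla\varphi*S^*\xi(x)=\sum_\beta D_\beta\xi_{a(x)}\nabla\varphi(x-p_{a(x)+\beta})+\xi_{a(x)}\,\nabla\varphi*S^*1(x).
\]
The last factor is $O(\eps)$ by (i), because $\int\delta_{p_a}da$ is a smooth function of $\eps x$.

(iii) Let $m$ be the symbol of $\partial^\mu\cG$ and $k-k'=\eps\ell$. The entry is $i\,\hat v'(\ell)\cdot k'\,(m(k')-m(k))$, and $\hat v'(\ell)\cdot k'=\hat v'(\ell)\cdot k$. Nonzero frequencies have length at least $c\eps$, so $|k|/|k'|$ and its inverse are at most $C(1+|\ell|)$. If $|\eps\ell|\le|k'|/2$, we use the mean value theorem. Otherwise we use $|k'|\le2\eps|\ell|$ and bound the two values of $m$ separately. The rapid decay of $\hat v'$ gives the estimate. A nonzero entry with $\max\{|k|,|k'|\}>2\kappa$ has $|\eps\ell|\ge\frac12\max\{|k|,|k'|\}$, which gives the last claim.

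(iv) The bounds follow from (ii) and $|m(k)|\le|k|^{|\mu|-2}$. Next, $\partial_tp_a=v(\eps t,\eps p_a)+\eps c_a$ with $c$ slow. So the time derivative is $S[\tilde v\cdot\nabla,\partial^\mu\cG]S'^*$ with $v'=v$, plus $\eps$ times operators of the original type with a slow weight and one more derivative. We conclude by (ii), (iii) and Young's inequality with the weight $|k|+L\eps$.
\end{proof}

\section{Continuum Elastodynamics}\label{sec:cont}

We need to solve the linearization of \eqref{eq:elast}. Let $F=\nabla Y\circ Y^{-1}$ and $\mathbb A[H,H]=D^2W_s(F)[HF,HF]$. Let $\mathbb P$ be the projection onto divergence free fields with mean zero.

\begin{lem}\label{lem:linel}
Let $\mathcal L$ be a linear map with smooth coefficients. For smooth sources and smooth initial values with $\mathbb Pv'(0)=v'(0)$, the system
\begin{align*}
\partial_\tau\Xi+v\cdot\nabla\Xi&=v'+\nabla v\,\Xi+f_1,\\
\partial_\tau v'&=\mathbb P\big(-v\cdot\nabla v'+\divo(\mathbb A\nabla\Xi)+\mathcal L(\Xi,\nabla\Xi,v')+f_2\big)
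\end{align*}
has a unique smooth solution on $[0,T_0]\times\T$.
\end{lem}
\begin{proof}
By \eqref{eq:DW} and the classical Gårding inequality,
\[
E_j=\sum_{|\mu|\le j}\int|\partial^\mu v'|^2+\mathbb A[\nabla\partial^\mu\Xi,\nabla\partial^\mu\Xi]+C|\partial^\mu\Xi|^2
\]
is equivalent to $\|v'\|_{H^j}^2+\|\Xi\|_{H^{j+1}}^2$ for large $C$. In its time derivative the projection drops out. The two coupling terms of highest order cancel, because $\mathbb A$ is symmetric. The transport terms are integrated by parts. Thus $\dot E_j\le C_j(E_j+1)$. For existence, let $J_\delta$ be a symmetric mollifier. Replace $v\cdot\nabla$ by $v\cdot\nabla J_\delta$ and put $J_\delta$ in front of the two coupling terms. This gives a linear ordinary differential equation in $H^{j+1}\times H^j$. By Friedrichs' commutator lemma it obeys the same estimate uniformly in $\delta$, and we let $\delta\to0$.
\end{proof}

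We can now prove the residual estimate.

\begin{prop}\label{prop:app}
Let $N\in\mathbb N$. There are polynomials in $\eps$ with smooth coefficients,
\[Y^\eps=Y+\eps Y_1+\dots,\qquad v^\eps=v+\eps v_1+\dots,\qquad h^\eps=h_{\nabla Y}+\eps h_1+\dots,\]
with $\divo v^\eps=0$, and a slow family $V$, such that the contours
\[
z_a=x_a+r\zeta_a,\qquad x_a=\eps^{-1}Y^\eps(\eps t,\eps a),\qquad\zeta_a=\zeta[h^\eps(\eps t,\eps a)]
\]
have the following properties. The family $b=u_s(z)-V\dth z$ is $\eps$ times a slow family, and
\begin{equation}\label{eq:res}
\res:=\cU[z]-\partial_tz-V\dth z=O(\eps^N),\qquad \partial_tz-b=v^\eps(\eps t,\eps z)+O(\eps^N)
\end{equation}
in $H^9(S^1)$, uniformly in $a$ and $t\le T_0/\eps$. Furthermore, $\nu=V/\gamma$ satisfies $|\nu-\frac12|\le C_0r^2$ for small $\eps$.
\end{prop}
\begin{proof}
In this proof we drop the superscript $\eps$ and let $\alpha=\eps a$ vary over all of $\T$. We have $x_{a+\beta}-x_a=\int_0^1\nabla Y(\alpha+s\eps\beta)\beta\,ds$. By the decay of $g_s$ and Lemma~\ref{lem:contour}, the functions $u_s(z)$ and $\Psi_s=(g_s*\rho)(z)$ are therefore smooth in $(\tau,\alpha,\eps)$, including $\eps=0$. At $\eps=0$ we have $\dth\Psi_s=\dth\Psi[\nabla Y,h]$. We derive three equations and solve them as formal power series.

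\emph{Centroids.} Let $f_\beta(\alpha)=\fint_{P_a}\fint_{P_{a+\beta}}\nabla g_s(x'-x)\,dx'dx$. Then $f_{-\beta}(\alpha)=-f_\beta(\alpha-\eps\beta)$, and so
\[
\fint_{P_a}u_s=\frac i2\sum_{\beta\ne0}\big(f_\beta(\alpha)-f_\beta(\alpha-\eps\beta)\big)=i\eps\divo\partial_F\mathcal W(\nabla Y,h)+O(\eps^2).
\]
We require that the centroid moves with the average of $u_s+v(\eps\,\cdot)$ over $P_a$. As $\Omega_h$ has centroid $0$, this reads
\begin{equation}\label{eq:a}
\partial_\tau Y=v\circ Y+\eps d,\qquad d=i\divo\partial_F\mathcal W(\nabla Y,h)+O(\eps).
\end{equation}

\emph{Shapes.} Given \eqref{eq:a}, we have $\partial_tz-v(\eps z)=\eps y$ with
\[y=d+r\partial_\tau\zeta-\eps^{-1}\big(v(Y+\eps r\zeta)-v(Y)\big).\]
We require
\begin{equation}\label{eq:b}
\Pi\dth\Psi_s=\eps\,\Pi(y\wedge\dth z).
\end{equation}

\emph{Mean flow.} Let $\rho_Y=(\det\nabla Y)^{-1}\circ Y^{-1}$. Define a density $\bar\rho$ by
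\[\int\bar\rho f=\int_\T\fint_{\Omega_{h(\alpha)}}f\big(Y(\alpha)+\eps ry'\big)\,dy'd\alpha.\]
It is smooth in all variables, and $\chi(\eps D)\bar\rho=\rho_Y+\eps^2\mathcal M$ with a smooth $\mathcal M$ of mean zero. By Lemma~\ref{lem:sums}(i), $\curl u_l(x)=(\chi(\eps D)\bar\rho-1)(\eps x)+O(\eps^\infty)$. To obtain $u_l=v(\eps\,\cdot)$ we thus need
\[
\mathcal C:=\eps\curl v-(\rho_Y-1)-\eps^2\mathcal M=0 .
\]
We impose $\mathcal C=0$ at $\tau=0$ and $(\partial_\tau+v\cdot\nabla)\mathcal C=0$. By \eqref{eq:a} the second condition is
\begin{equation}\label{eq:c}
(\partial_\tau+v\cdot\nabla)\curl v=-\divo\big(\rho_Y\,d\circ Y^{-1}\big)+\eps(\partial_\tau+v\cdot\nabla)\mathcal M .
\end{equation}

At order $\eps^0$, equation \eqref{eq:b} holds for $h=h_{\nabla Y}$. Since $-\divo(if)=\curl f$, the equations \eqref{eq:a} and \eqref{eq:c} then follow from \eqref{eq:elast} and \eqref{eq:DW}. Suppose that all coefficients of order less than $j$ are known. By Proposition~\ref{prop:steady}, \eqref{eq:b} gives $h_j=D_Fh_F[\nabla Y_j]$ plus a known term. With this, \eqref{eq:a} and \eqref{eq:c} become a system of the type in Lemma~\ref{lem:linel} for $v'=v_j$ and $\Xi=Y_j\circ Y_0^{-1}$, where $Y_0$ is the leading term. Here we use that all terms in \eqref{eq:c} have mean zero. The condition $\mathcal C(0)=0$ prescribes $\divo\Xi(0)$ as a known function with mean zero. We let $\Xi(0)$ be the gradient field with this divergence, set $v_j(0)=0$, and solve.

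We truncate after the order $N+1$. Then $u_l=v(\eps\,\cdot)+O(\eps^N)$ with all derivatives. Consider the normal defect
\[\big(\partial_tz-u_s(z)-v(\eps z)\big)\wedge\dth z.\]
Its mean is zero, since the area is constant. Its integral against $\zeta$ is $O(\eps^N)$ by \eqref{eq:a}. Its projection under $\Pi$ is $O(\eps^N)$ by \eqref{eq:b}. As $\zeta$ is close to $e^{i\theta}$, the defect itself is $O(\eps^N)$. Now \eqref{eq:res} and the claim on $b$ hold with
\[V=\big(u_s(z)+v(\eps z)-\partial_tz\big)\cdot\dth z/|\dth z|^2.\]
At $\eps=0$ we have $ru_s(z)=\frac{i}{2\pi}e^{i\theta}+O(r^2)$, which gives the bound for $\nu$.
\end{proof}

\section{Vortex Dynamics}\label{sec:vortex}

From now on $z$ is given by Proposition~\ref{prop:app} with $N=40$, and $P_a$ are its patches. If the patches are translated by vectors $\xi_a$, the second variation of the short-range energy is
\[
Q(\xi)=\frac12\sum_a\sum_{\beta\ne0}B_{a,\beta}[D_\beta\xi_a,D_\beta\xi_a],\qquad B_{a,\beta}=\fint_{P_a}\fint_{P_{a+\beta}}\nabla^2g_s(x-x')\,dx'dx .
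\]
The next theorem adapts the atomistic Gårding inequality of \cite{Braun}, and its proof, to this form.

\begin{thm}\label{thm:garding}
If $r$ is small in terms of $\cK$ and $\eps$ is small, then
\[Q(\xi)\ge\tfrac{\lambda_1}2\|D\xi\|^2-C\eps^2\|\xi\|^2\qquad\text{for all }\xi\text{ and }0\le t\le T_0/\eps .\]
\end{thm}
\begin{proof}
Take a finite smooth partition $\sum_j\varrho_j^2=1$ of $\T$ such that $\nabla Y$ is within $\delta$ of some $F_j\in\cK$ on the support of $\varrho_j$. For $\eps a$ in this support,
\[|B_{a,\beta}-\nabla^2g_s(F_j\beta)|\le\big(C_0(\delta+r)+C\eps\big)|\beta|^{-10}.\]
We insert $\sum_j\varrho_j^2(\eps a)$ into $Q$ and freeze the coefficients, at the cost $(C_0(\delta+r)+C\eps)\|D\xi\|^2$. Next we use
\[|D_\beta(\varrho_j\xi)_a-\varrho_j(\eps a)D_\beta\xi_a|\le C\eps|\beta||\xi_{a+\beta}|\]
to move $\varrho_j$ inside the differences, apply \eqref{eq:frozen} to each $\varrho_j\xi$, and move $\varrho_j$ out again. This gives
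\[
Q(\xi)\ge\big(\lambda_1-C_0(\delta+r)-C\eps\big)\|D\xi\|^2-C\eps\|\xi\|\big(\|D\xi\|+\eps\|\xi\|\big).
\]
We choose $\delta$ small and apply Young's inequality.
\end{proof}

We enlarge $L$ so that $Q(\xi)+\lambda_1L^2\eps^2\|\xi\|^2\ge\frac{\lambda_1}2\|\xi\|_\cX^2$.

We turn to the linearized equation. A perturbation of the vorticity is a measure $\tilde\sigma=\sum_a(z_a)_\#(\sigma_a\,d\theta)$ on the contours, with density $\sigma\in\ell^2(L^2(S^1))$. We write $\langle\cdot,\cdot\rangle$ for the scalar product of this space. Let $G\sigma$, $G_s\sigma$ and $G_l\sigma$ be the values on the contours of $(-\Delta)^{-1}\tilde\sigma$, $g_s*\tilde\sigma$ and $\cG\tilde\sigma$. As we will verify in the proof of Theorem~\ref{thm:main}, the linearized equation is
\begin{equation}\label{eq:lin}
\partial_t\sigma=\gamma\,\dth(G\sigma-\nu\sigma).
\end{equation}

For now let every $\sigma_a$ have mean zero, so that $G=G_s+G_l$. We separate translations from changes of shape. Set
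\[
(T\xi)_a=\gamma\,\xi_a\wedge\dth z_a,\qquad(M\sigma)_a=r\int\sigma_a\zeta_a\,d\theta .
\]
Then $MT=I$ and $\gamma M\dth=-iT^*$. We write
\[\sigma=T\xi+\eta,\qquad \xi=M\sigma,\qquad M\eta=0.\]
For smooth $\phi$, the divergence theorem and Taylor's formula give
\begin{equation}\label{eq:taylor}
\begin{aligned}
\int(T\xi)_a\,\phi(z_a)\,d\theta&=\xi_a\cdot\fint_{P_a}\nabla\phi=\frac1\pi\int\!\!\int_0^1\xi_a\cdot\nabla\phi(x_a+sr\zeta_a)\,(\zeta_a\wedge\dth\zeta_a)\,s\,ds\,d\theta,\\
\int\eta_a\,\phi(z_a)\,d\theta&=r^2\int\!\!\int_0^1\eta_a\,\nabla^2\phi(x_a+sr\zeta_a)[\zeta_a,\zeta_a]\,(1-s)\,ds\,d\theta .
\end{aligned}
\end{equation}
Let $\psi_a=\gamma g_s*\mathbf 1_{P_a}$. The potential $g_s*\tilde\sigma$ of a translation of the patch $P_a$ is $-\xi_a\cdot\nabla\psi_a$. Also $\nu T\xi=\xi\wedge(u_s(z)-b)$ and $\xi\wedge u_s=-\xi\cdot\nabla g_s*\rho$. Hence
\begin{equation}\label{eq:transl}
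(G_s-\nu)T\xi=\Phi\xi+\xi\wedge b,\qquad(\Phi\xi)_a:=-\sum_{\beta\ne0}D_\beta\xi_a\cdot\nabla\psi_{a+\beta}(z_a).
\end{equation}
The operator $\Phi$ involves only differences of $\xi$, and $T^*\Phi$ is the symmetric operator with quadratic form $Q$.

Let $\cF=\ell^2(\Pi L^2(S^1))$. The map $\eta\mapsto\hat\eta=\Pi\eta$ is a bijection from $\ker M$ onto $\cF$, since $\zeta_a$ is close to $e^{i\theta}$. Let $\sE$ be its inverse. We define
\begin{gather*}
\sK=T^*(G_lT+\Phi),\qquad \sC=\sE^*(G_lT+\Phi),\qquad \sA=\sE^*(\nu-G)\sE,\\
\sJ=\Pi\big(\dth+\gamma^{-1}TiT^*\big)\Pi .
\end{gather*}
All adjoints refer to the $\ell^2$ and $L^2$ products. Thus $\sK$ and $\sA$ are symmetric and $\sJ$ is antisymmetric. Let $\sA_0$ be the multiplier $\frac12(1-\frac1{|m|})$, so that $\sA_0\ge\frac14$ on $\cF$. For a time dependent operator, we write $\mathsf B\prec c$ if $\|\mathsf B\|\le C_0c$ and $\|\dot{\mathsf B}\|\le C\eps$.

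\begin{lem}\label{lem:blocks}
We have $\sK\prec1$ on $\cX$ and on $\ell^2$. From $\cX$ to $\cF$ we have $\sC\prec r$ and $\sE^*\Phi\prec r$. On $\cF$, each of the operators $\sE-I$, $\sJ-\dth$, $\sA-\sA_0$ and $\sE^*(\nu-G_s)\sE-\sA_0$ is $\prec r$.
\end{lem}
\begin{proof}
The family $\zeta_a$ is slow and $\|\zeta_a-e^{i\theta}\|_{H^{10}}\le C_0r^2$. This gives the claims for $\sE$ and $\sJ$, because $\gamma^{-1/2}T\xi=\pi^{-1/2}\xi\wedge\dth\zeta$.

By \eqref{eq:taylor}, the operators $T^*G_lT$, $\sE^*G_lT$ and $\sE^*G_l\sE$ are averages, with bounded slow weights, of the operators in Lemma~\ref{lem:sums}(iv). They have $|\mu|=2,3,4$ and prefactors $1,r^2,r^4$, respectively.

The kernel of $\Phi$ is slow and decays rapidly in $\beta$. So \eqref{eq:taylor} gives $T^*\Phi\prec1$ from $\cX$ to $\ell^2$, and $\sE^*\Phi\prec r$.

In the kernel of $G_s$, constants do not matter on densities with mean zero. Up to constants, the kernel is $-\frac1{2\pi}\log|e^{i\theta}-e^{i\theta'}|+O(r)$ on a single contour and $O(r|\beta|^{-10})$ between different contours. The logarithm is the multiplier $1/(2|m|)$. The time derivatives of the remainders are $O(\eps(1+|\beta|)^{-10})$. Together with $|\nu-\frac12|\le C_0r^2$, this proves the lemma.
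\end{proof}

\begin{thm}\label{thm:linear}
Let $r$ be small in terms of $\cK$, and let $\eps$ be small. If $\sigma$ solves \eqref{eq:lin} and every $\sigma_a$ has mean zero, then
\[\|\sigma\|_*^2:=\|\xi\|_\cX^2+\|\eta\|^2+\langle G_l\sigma,\sigma\rangle\]
satisfies $\|\sigma(t)\|_*\le C\|\sigma(t_0)\|_*$ for $0\le t_0\le t\le T_0/\eps$. In particular, $\|\sigma(t)\|\le C\eps^{-1}\|\sigma(t_0)\|$.
\end{thm}
\begin{proof}
Equation \eqref{eq:lin} is a bounded perturbation of a transport equation, so by density we may assume $\sigma\in C(H^2)\cap C^1(H^1)$. Set
\[
\phi=\cG\tilde\sigma,\qquad m_s=\Phi\xi+(G_s-\nu)\eta,\qquad m=G_l\sigma+m_s .
\]
Since $0\le\chi\le1$, we have $\|\nabla\phi\|\le\|\sigma\|_*$. Also $\|m_s\|\le C\|\sigma\|_*$. By \eqref{eq:transl} the equation reads
\begin{equation}\label{eq:lin2}
\partial_t\sigma=\gamma\dth(m+\xi\wedge b).
\end{equation}
We subtract $\dot T\xi=\gamma\dth(\xi\wedge\partial_tz)$ and use \eqref{eq:res}. Set $\xi_a^\sharp=\eps\nabla v^\eps(\eps t,\eps x_a)\xi_a$. Since $\nabla v^\eps$ has trace zero, $-\gamma\dth(\xi\wedge v^\eps(\eps t,\eps z))=T\xi^\sharp+O(\eps^2|\xi|)$. Therefore
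\begin{equation}\label{eq:lin3}
T(\dot\xi-\xi^\sharp)+\dot\eta=\gamma\dth m+O(\eps\|\sigma\|_*),\qquad\|\xi^\sharp\|_\cX\le C\eps\|\xi\|_\cX .
\end{equation}
We apply $M$ and use $M\dot\eta=-\dot M\eta=O(\eps\|\eta\|)$. This gives, in $\ell^2$,
\begin{equation}\label{eq:xidot}
\dot\xi=-iT^*m+\xi^\sharp+O(\eps\|\sigma\|_*),\qquad\text{and hence}\qquad\|\dot\xi\|\le C\|\sigma\|_* .
\end{equation}

\emph{Step 1: The modulated energy.} Define the quadratic form
\[
\cH_s(\xi,\eta)=Q(\xi)+2\langle\Phi\xi,\eta\rangle+\langle(G_s-\nu)\eta,\eta\rangle
\]
and $\cH=\cH_s+\langle G_l\sigma,\sigma\rangle$. We claim that
\begin{equation}\label{eq:Hdot}
|\dot\cH|\le C\eps\|\sigma\|_*^2 .
\end{equation}
The form $\cH_s$ is bounded in the norm $\|\xi\|_\cX+\|\eta\|$, and its explicit time derivative is $O(\eps)$ in this norm. By \eqref{eq:transl}, the derivative of $\frac12\cH_s$ in an arbitrary direction $(\xi',\eta')$ is
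\[\langle m_s,T\xi'+\eta'\rangle-\langle\eta,\xi'\wedge b\rangle.\]
We use this formula for $(\dot\xi-\xi^\sharp,\dot\eta)$, and we use boundedness for $(\xi^\sharp,0)$. With \eqref{eq:lin3}, \eqref{eq:xidot} and $b=O(\eps)$ we find
\[
\tfrac12\tfrac d{dt}\cH_s=\gamma\langle m_s,\dth m\rangle+O(\eps\|\sigma\|_*^2).
\]
For the long-range part we use \eqref{eq:lin2} and the identity $(\xi\wedge q)b-(\xi\wedge b)q=(b\wedge q)\xi$ with $q=\dth z$. This gives
\begin{align*}
\tfrac12\tfrac d{dt}\langle G_l\sigma,\sigma\rangle&=\langle\partial_t\sigma,\phi(z)\rangle+\langle\sigma,\partial_tz\cdot\nabla\phi(z)\rangle\\
&=\gamma\langle G_l\sigma,\dth m\rangle+I_1+I_2+I_3,
\end{align*}
where
\[
I_1=\langle\eta,b\cdot\nabla\phi\rangle,\qquad I_2=\gamma\langle b\wedge\dth z,\xi\cdot\nabla\phi\rangle,\qquad I_3=\langle\sigma,(\partial_tz-b)\cdot\nabla\phi\rangle .
\]
The two main terms add up to $\gamma\langle m,\dth m\rangle=0$. Lemma~\ref{lem:sums}(ii) gives $|I_1|\le C\eps\|\sigma\|_*^2$.

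The function $b\wedge\dth z=u_s(z)\wedge\dth z$ has mean zero, so it equals $\eps\dth c$ with $c$ slow. Then
\[I_2=-\gamma\eps\int\sum_ac_a\nabla^2\phi(z_a)[\xi_a,\dth z_a]\,d\theta.\]
The last estimate in Lemma~\ref{lem:sums}(ii), applied for each $\theta$, gives $|I_2|\le C\eps\|\xi\|_\cX\|\nabla\phi\|$.

Let $\tilde v=v^\eps(\eps t,\eps\,\cdot)$. By \eqref{eq:res} and the antisymmetry of $\tilde v\cdot\nabla$, the term $I_3$ equals $\frac12\int[\tilde v\cdot\nabla,\cG]\tilde\sigma\,d\tilde\sigma$ up to $O(\eps^{N-1}\|\sigma\|_*^2)$. By Lemma~\ref{lem:sums}(iii),
\[
|I_3|\le C\eps\big\||D|^{-1}\tilde\sigma_\low\big\|^2+C\eps\|\sigma\|_*^2\le C\eps\|\tilde\sigma_\low\|^2+C\eps\|\sigma\|_*^2 .
\]
Here we used that $\chi$ is bounded below for $|k|\le\kappa/2$. Finally, $\|\tilde\sigma_\low\|\le C(\|\xi\|_\cX+\|\eta\|)$ by \eqref{eq:taylor} and Lemma~\ref{lem:sums}(ii). This proves \eqref{eq:Hdot}.

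\emph{Step 2: The energy of the shape modes.} The operator $J=(I-TM)\dth=\dth+\gamma^{-1}TiT^*$ is antisymmetric and takes values in $\ker M$. Hence $J=\sE\Pi J=J\Pi\sE^*$. We apply $\Pi(I-TM)$ to \eqref{eq:lin3}, and we use \eqref{eq:transl} in \eqref{eq:xidot}. The result is
\begin{equation}\label{eq:block}
\dot\xi=-i(\sK\xi+\sC^*\hat\eta)+f_1,\qquad\dot{\hat\eta}=\gamma\sJ(\sC\xi-\sA\hat\eta)+f_2,
\end{equation}
with $\|f_1\|_\cX+\|f_2\|\le C\eps\|\sigma\|_*$. We decouple the second equation by solving
\begin{equation}\label{eq:ricc}
\sR=\sA^{-1}\big(\sC+\gamma^{-1}\sJ^{-1}\sR\,i\,(\sK+\sC^*\sR)\big)
\end{equation}
for an operator $\sR\colon\cX\to\cF$. Recall that $\gamma^{-1}=\pi r^2$. By Lemma~\ref{lem:blocks}, the right side is a contraction of the unit ball for small $r$. Differentiating the equation in time, we see that its solution satisfies $\sR\prec r$. For $\vartheta=\hat\eta-\sR\xi$, the terms with $\xi$ cancel by \eqref{eq:ricc}, and we obtain
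\[
\dot\vartheta=(-\gamma\sJ\sA+\sR i\sC^*)\vartheta+O(\eps\|\sigma\|_*).
\]
This equation is again Hamiltonian. Set
\[
\tilde\sJ=\gamma\sJ-\sR i\sR^*,\qquad \sP=\tilde\sJ^{-1}\sR i,\qquad\tilde\sK=\sK+\sC^*\sR+\sR^*\sC-\sR^*\sA\sR,\qquad\tilde\sA=\sA+\sP\tilde\sK\sP^* .
\]
Then $\tilde\sJ$ is antisymmetric, $\tilde\sK$ and $\tilde\sA$ are symmetric, and $\tilde\sA-\sA_0\prec r$. Equation \eqref{eq:ricc} gives $\tilde\sJ(\sA\sR-\sC)=\sR i\tilde\sK$, that is, $\sA\sR-\sC=\sP\tilde\sK$. Taking adjoints, we get
\[
\tilde\sJ\tilde\sA=\tilde\sJ\sA+\sR i(\sR^*\sA-\sC^*)=\gamma\sJ\sA-\sR i\sC^* .
\]
So $\dot\vartheta=-\tilde\sJ\tilde\sA\vartheta+O(\eps\|\sigma\|_*)$. Note that $\tilde\sA\vartheta\in H^1$ by \eqref{eq:ricc}. We conclude that
\begin{equation}\label{eq:fast}
\big|\tfrac d{dt}\langle\tilde\sA\vartheta,\vartheta\rangle\big|\le C\eps\|\sigma\|_*^2 .
\end{equation}

\emph{Step 3: A positive combination.} Let
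\[\mathcal E=\cH+2\langle\tilde\sA\vartheta,\vartheta\rangle+\lambda_1L^2\eps^2\|\xi\|^2 .\]
The second term reverses the sign of the shape modes in $\cH$. The third term pays for the lower order term in the Gårding inequality. Theorem~\ref{thm:garding} and Lemma~\ref{lem:blocks} give
\[
\mathcal E\ge\tfrac{\lambda_1}2\|\xi\|_\cX^2+\langle\sA_0\hat\eta,\hat\eta\rangle+\langle G_l\sigma,\sigma\rangle-C_0r\big(\|\xi\|_\cX^2+\|\hat\eta\|^2\big).
\]
So $\mathcal E$ is equivalent to $\|\sigma\|_*^2$ for small $r$. By \eqref{eq:xidot}, \eqref{eq:Hdot} and \eqref{eq:fast} we have $\dot{\mathcal E}\le C\eps\mathcal E$, and Grönwall's inequality gives the first claim. The second follows from $C^{-1}\eps\|\sigma\|\le\|\sigma\|_*\le C\|\sigma\|$.
\end{proof}

We come to the main theorem.

\begin{thm}\label{thm:main}
For every compact set $\cK\subset\mathcal V$ there is an $r_0>0$ such that the following holds for $0<r\le r_0$. Let $T_0>0$, and let $(Y,v)$ be a smooth solution of \eqref{eq:elast} on $[0,T_0]$ with $W=W_{\rm CB}$ and $\nabla Y\in\cK$. Let $z$ and $Y_1$ be given by Proposition~\ref{prop:app} with $N=40$. Set
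\[F=\nabla Y\circ Y^{-1},\qquad A^\eps=(Y+\eps Y_1)^{-1}.\]
Then there are $\eps_0,C>0$ with the following property. Let $\eps=1/n\le\eps_0$, and let the initial contours satisfy
\[\max_a\|Z_a(0)-z_a(0)\|_{H^2(S^1)}\le\eps^{33}.\]
Then for $0\le t\le T_0/\eps$ the solution of the Euler equations consists of patches whose boundaries have parametrizations with $\|Z_a(t)-z_a(t)\|_{H^2}\le\eps^{18}$. Its rescaled velocity satisfies
\begin{equation}\label{eq:main}
\sup_{[0,T_0]\times\T}\big|u^\eps-v-w_F\big(FA^\eps/\eps\big)\big|\le C\eps|\log\eps| .
\end{equation}
In particular, for every $\tau\in[0,T_0]$,
\[u^\eps\rightharpoonup v,\qquad u^\eps\otimes u^\eps\rightharpoonup v\otimes v+\mathcal R(F)\qquad\text{weakly-$*$ in }L^\infty(\T).\]
\end{thm}

\begin{rem}
Passing to the limit in the Euler equations gives the closed system
\[
\partial_\tau v+\divo\big(v\otimes v+\mathcal R(F)\big)+\nabla p=0,\qquad\partial_\tau F+v\cdot\nabla F=\nabla v\,F,\qquad\divo v=0 ,
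\]
which is of the type proposed in \cite{MPP}. One can also achieve \eqref{eq:main} with $C^\infty$ solutions. For fixed $\eps$, mollifying the initial vorticity on a sufficiently small scale changes the velocity by at most $\eps$ on $[0,T_0]$, by the stability of Yudovich solutions.
\end{rem}

\begin{proof}
We solve \eqref{eq:contour} for $Z=z+e$, with the function $V$ from Proposition~\ref{prop:app}. We use the space $\mathcal Y=\ell^2(H^2(S^1))$. There are $\eps^{-2}$ contours. The self-interaction of each is covered by Lemma~\ref{lem:contour}, and all other kernels are smooth with bounds $C|\log\eps|$. So the first two derivatives of $\cU$ are bounded by $C\eps^{-3}$ on a ball of fixed radius around $z$ in $\mathcal Y$. In particular, the equation is semilinear, and it has a solution as long as $e$ stays in this ball. We have
\begin{equation}\label{eq:err}
\partial_te+V\dth e=\cU'[z]e+f,\qquad\|f\|_{\mathcal Y}\le C\eps^{-3}\|e\|_{\mathcal Y}^2+C\eps^{39}.
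\end{equation}

We split $e$ into its normal and tangential parts,
\[
e=\sigma\mathsf n+\mu V\dth z,\qquad\mathsf n=\frac{-i\,\dth z}{\gamma|\dth z|^2},\qquad\sigma=\gamma\,e\wedge\dth z .
\]
The variation of $\Psi\circ z$ in the direction $e$ is $G\sigma+\nabla\Psi\cdot e=G\sigma+\cU[z]\wedge e$. Linearizing \eqref{eq:flux} therefore gives
\[\cU'[z]e\wedge\dth z=\dth G\sigma+\dth\cU[z]\wedge e.\]
Invariance under reparametrization gives $\cU'[z](\lambda\dth z)=\lambda\dth\cU[z]$ for scalar functions $\lambda$. With $\cU[z]=\partial_tz+V\dth z+\res$, equation \eqref{eq:err} becomes
\begin{equation}\label{eq:tri}
\partial_t\sigma=\gamma\dth(G\sigma-\nu\sigma)+f_3,\qquad\partial_t\mu+V\dth\mu=-\frac{\partial_tV}V\mu+\mathsf B\sigma+f_4 .
\end{equation}
Here $\|f_3\|_{\mathcal Y}+\|f_4\|_{\mathcal Y}\le C\|f\|_{\mathcal Y}+C\eps^{40}\|e\|_{\mathcal Y}$. The operator
\[\mathsf B\sigma=\big(\cU'[z](\sigma\mathsf n)-\sigma(\partial_t+V\dth)\mathsf n\big)\cdot\frac{\dth z}{V|\dth z|^2}\]
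has norm at most $C\eps^{-3}$ on $\mathcal Y$.

We estimate the propagator of the homogeneous system \eqref{eq:tri} on $[0,T_0/\eps]$. Write $\dth G=\frac12\mathsf H+\mathsf S$, where $\mathsf H$ is the multiplier $i\operatorname{sgn}m$ on each contour. The operator $\mathsf S$ has a regular kernel and maps $\ell^2(L^2)$ to $\mathcal Y$ with norm at most $C\eps^{-3}$. The means of the $\sigma_a$ are conserved, and they act on the part with mean zero as a source of relative size $C\eps^{-3}$. By Theorem~\ref{thm:linear} and Duhamel's formula, the propagator for $\sigma$ is bounded by $C\eps^{-5}$ in $\ell^2(L^2)$.

Next, let $\mathsf V\sigma=\dth(V\sigma)$ and $\sigma_2=\mathsf V^2\sigma$. We use the norm $\|\sigma_2\|_V^2=\langle V\sigma_2,\sigma_2\rangle$, for which $\mathsf V$ is antisymmetric. We have $\partial_tV=O(\eps)$ in $H^9$, and $[\mathsf H,V]$ maps $H^{-2}$ to $H^2$. In particular,
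\[|\langle V\sigma_2,\mathsf H\sigma_2\rangle|=\tfrac12|\langle\sigma_2,[V,\mathsf H]\sigma_2\rangle|\le C\|\sigma_2\|\|\sigma\|.\]
It follows that
\[
\tfrac d{dt}\|\sigma_2\|_V\le C\eps\|\sigma_2\|_V+C\eps^{-3}\|\sigma\| .
\]
So the propagator for $\sigma$ is bounded by $C\eps^{-9}$ in $\mathcal Y$. For $\mu$ we estimate $(V\dth)^j\mu$, $j\le2$, in $L^2(d\theta/V)$, where $V\dth$ is antisymmetric. Again the growth rate is $C\eps$. Including the source $\mathsf B\sigma$, the whole propagator is bounded by $C\eps^{-13}$ in $\mathcal Y$.

We have $\|e(0)\|_{\mathcal Y}\le\eps^{32}$. As long as $\|e\|_{\mathcal Y}\le\eps^{18}$, Duhamel's formula gives
\[
\|e(t)\|_{\mathcal Y}\le C\eps^{-13}\eps^{32}+C\eps^{-14}\big(\eps^{-3}\eps^{36}+\eps^{39}\big)\le C\eps^{19}.
\]
By continuity, for small $\eps$ the solution exists and satisfies this bound up to $T_0/\eps$.

It remains to prove \eqref{eq:main}. The vorticities of $Z$ and $z$ are bounded and differ by $C\eps^{16}$ in $L^1$. Since $|\nabla g^n(x)|\le C/\dist(x,n\Lambda)$, their velocities differ by at most $C\eps^8$. For the contours $z$ we know that $u_l=v(\eps t,\eps\,\cdot)+O(\eps)$. To treat $u_s$, fix $(t,x)$ and set $F=F(\eps t,\eps x)$ and $a_*=A^\eps(\eps t,\eps x)/\eps$. By Taylor's formula,
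\[
z_a=x+F(a-a_*)+r\zeta[h_F]+O\big(\eps(1+|a-a_*|^2)\big).
\]
Without the error term this is a translate of the steady lattice, and its velocity at $x$ is $w_F(Fa_*)$. The kernel $\nabla g_s$ decays rapidly and has a singularity of order $|x|^{-1}$. Its integral over a strip of width $C\eps$ around a contour is therefore $O(\eps|\log\eps|)$. Hence $u_s(x)=w_F(Fa_*)+O(\eps|\log\eps|)$, which proves \eqref{eq:main}.

The function $y\mapsto w_F(Fy)$ is $\Lambda$-periodic with mean zero and depends continuously on $F$. The weak limits follow by periodic averaging in the variable $\alpha=A^\eps(\tau,X)$.
\end{proof}

The simplest solutions of \eqref{eq:elast} are the laminar waves that Kelvin considered.

\begin{cor}\label{cor:kelvin}
Let $r$ be small and $T_0>0$. Let $U=U(X_2)\not\equiv0$ be a smooth function on $\T$ with mean zero that is sufficiently small in $C^2$. Then there are uniformly bounded solutions $u^\eps$ of the Euler equations on $[0,T_0]\times\T$ such that $u^\eps\rightharpoonup\partial_\tau\varphi(\tau,X_2)\,e_1$ for every $\tau$, where
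\[
\partial_\tau^2\varphi=c^2(\partial_2\varphi)\,\partial_2^2\varphi,\qquad\varphi(0)=0,\qquad\partial_\tau\varphi(0)=U .
\]
The wave speed is given by $c^2(s)=\frac{d^2}{ds^2}W_{\rm CB}({\rm Id}+s\,e_1\otimes e_2)$ and satisfies $c^2(0)=\frac1{16\pi}+O(r)$. The limit does not solve the Euler equations.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:tri} and Lemma~\ref{lem:frozen}, we can take for $\cK$ a compact neighborhood of the identity in $SL(2)$. The value of $c^2(0)$ follows from Proposition~\ref{prop:tri} and the formula after \eqref{eq:DW}. For small $U$, this strictly hyperbolic equation has a smooth solution on $[0,T_0]$ with $\partial_2\varphi$ small. Then $Y=\alpha+\varphi(\tau,\alpha_2)e_1$ solves \eqref{eq:elast}, since the second component of the force is a derivative in $X_2$ and is absorbed by the pressure. So Theorem~\ref{thm:main} applies.

A shear flow with mean zero solves the Euler equations only if it is steady. That would mean $\varphi=\tau U$, hence $U''=0$ and $U=0$.
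\end{proof}

\appendix
\section{The Self-Induced Velocity of a Patch}

\begin{lem}\label{lem:contour}
For every integer $k\ge2$, the map
\[
\cU_0[\zeta](\theta)=-\frac1{2\pi^2}\int\log|\zeta(\theta)-\zeta(\theta')|\,\zeta'(\theta')\,d\theta'
\]
is real analytic from a neighborhood of $e^{i\theta}$ in $H^k(S^1)$ to $H^k(S^1)$. We have $\cU_0[e^{i\theta}]=\frac i{2\pi}e^{i\theta}$.
\end{lem}
\begin{proof}
Write $\zeta=e^{i\theta}+f$ and $q=(f(\theta)-f(\theta'))/(e^{i\theta}-e^{i\theta'})$. The mean of $\cU_0$ is analytic in $f$, by the expansion of $\log|1+q|$. Furthermore,
\[
\dth\cU_0=-\frac1{2\pi^2}\sum_{j\ge0}{\rm p.v.}\!\int\operatorname{Re}\Big(\frac{\zeta'(\theta)\,(-q)^j}{e^{i\theta}-e^{i\theta'}}\Big)\zeta'(\theta')\,d\theta' .
\]
For $f=e^{im\theta}$, the quotient $q$ is, up to sign, a sum of $|m|$ monomials in $e^{i\theta},e^{i\theta'}$ of total degree $m-1$. Also
\[{\rm p.v.}\!\int\frac{e^{il\theta'}}{e^{i\theta}-e^{i\theta'}}\,d\theta'=\pm\pi e^{i(l-1)\theta}.\]
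So, up to reflections and a shift by $j+1$, the Fourier coefficients of the $j$-th term are dominated by the convolution of two copies of $|\widehat{\zeta'}|$ and $j$ copies of $|\widehat{f'}|$. Since $H^{k-1}$ is an algebra, this term is a bounded multilinear map into $H^{k-1}$ with norm at most $C^{j+1}$. The series converges for small $\|f\|_{H^k}$. The value at the circle follows from the multiplier $1/(2|m|)$ of $-\frac1{2\pi}\log|e^{i\theta}-e^{i\theta'}|$.
\end{proof}

\section{Stability of the Triangular Lattice}\label{app:tri}

\begin{proof}[Proof of Proposition~\ref{prop:tri}]
By rotation invariance it suffices to consider $\sD=\sD_{\rm Id}$. By its definition, this periodic function has the Fourier coefficients $\frac1{2\pi}\nabla^2\log|\beta|$ for $\beta\ne0$, and $\sD(k)-k\otimes k/|k|^2\to0$ as $k\to0$. Hence its trace is constant and equal to $1$. Its eigenvalues are $\frac12(1\pm|B|)$, where
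\[B=\sD_{11}-\sD_{22}-2i\sD_{12}\]
has the Fourier coefficients $-1/(\pi\beta^2)$.

Set $k=2\sqrt\pi\,q$. In the variable $q$, the period lattice $\Lambda'$ is triangular with cell area $\pi$. Its minimal distance $d$ satisfies $d^2=2\pi/\sqrt3$. The Fourier coefficients give $\partial_{\bar q}^2B=\pi\delta_{\Lambda'}-1$, and we know that $B-\bar q/q\to0$ at $0$. These two properties determine a periodic function uniquely. Let $\wp$ and $\zeta_W$ be the Weierstrass functions of $\Lambda'$. By Legendre's relation and the sixfold symmetry, $\zeta_W(q)-\bar q$ is periodic. We obtain Tkachenko's formula
\[
B=\tfrac12\big(\wp-(\zeta_W-\bar q)^2\big),
\]
since the right side has both properties.

Let $G_j=\sum_{\omega\in\Lambda'\setminus\{0\}}\omega^{-j}$. The Laurent series are $q\zeta_W=1-s$ and $q^2\wp=1+p$, with
\[s=\sum_{j\ge1}G_{6j}q^{6j},\qquad p=\sum_{j\ge1}(6j-1)G_{6j}q^{6j}.\]
Thus, with $x=|q|^2$,
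\begin{equation}\label{eq:B}
2q^2B=2x-x^2+p+2(1-x)s-s^2 .
\end{equation}
In the Voronoi cell we have $y:=x/d^2\le\frac13$. The Epstein zeta function of the triangular lattice gives
\[d^{6j}|G_{6j}|\le\sum_{\omega\ne0}|d/\omega|^6=6\,\zeta(3)\,\frac{4\pi^3}{81\sqrt3}<6.38,\]
where $\zeta(3)$ is the value of Riemann's zeta function. Since $y^3\le\frac1{27}$, summing the series yields
\[
|s|\le6.38\cdot\tfrac{27}{26}\,y^3\le6.63\,y^3,\qquad|p|\le6.38\cdot\tfrac{27\cdot136}{26^2}\,y^3\le11.56\,y^2 .
\]
Moreover, $y|1-d^2y|\le0.07$ on $[0,\frac13]$. So the last three terms in \eqref{eq:B} are bounded by
\[(11.56+0.93+0.55)\,y^2=13.04\,y^2.\]
On the other hand, $x^2=\frac{4\pi^2}3y^2>13.15\,y^2$ and $2x-x^2\ge0$. Therefore $|B|\le1-x/250$, which proves stability.

Finally, \eqref{eq:B} gives $B=\frac{\bar q}q(1-\frac x2)+O(x^2)$. For $k=te_2$ this means $\sD_{11}=\frac12(1+\operatorname{Re}B)=\frac x4+O(x^2)$, with $x=t^2/(4\pi)$.
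\end{proof}

\end{document}
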